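\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n_\nu}
\newcommand{\Rn}{\mathbb{R}^{n+1}_{\nu+1}}
\newcommand{\On}{{\rm O}(\nu+1,n-\nu)}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\pr}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\vskip0.2cm}

\title[Harmonic maps into pseudohyperbolic manifolds]{Existence, uniqueness and regularity for harmonic maps into pseudohyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

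\subjclass[2020]{58E20; 53C43; 53C50; 35B45; 22E40}
\keywords{Harmonic map; Eells-Sampson theorem; Anti-de Sitter space; Pseudohyperbolic space; Anosov representation}

\begin{document}

\begin{abstract}
We extend the theorems of Eells-Sampson, Hartman, Donaldson and Corlette from hyperbolic space to the pseudohyperbolic spaces $\Hn$ of every dimension and signature, for closed domains $M$ of every dimension. We prove that an irreducible representation of $\pi_1(M)$ admits an equivariant harmonic map into a half-space of $\Hn$ if and only if it preserves a nonempty convex subset of $\Hn$, and that this map is unique up to sign. We also give an existence criterion for reductive representations. Every map from $M$ into a convex cocompact pseudohyperbolic manifold, for instance a quasi-Fuchsian anti-de Sitter spacetime, is homotopic to a harmonic map, which is unique unless the image of $\pi_1(M)$ is cyclic. The proofs rest on a convexity property of the Lagrange multiplier and on two local results for maps with $\la u(x),u(y)\ra\leq0$: weak solutions are smooth, and the indefinite energy controls all derivatives of the induced metric. Neither result needs a smallness assumption.
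\end{abstract}

\maketitle

\section{Introduction}
\vskip0.3cm

Let $M$ be a closed connected Riemannian manifold with universal cover $\tM$. The global theory of harmonic maps into negatively curved spaces starts from the following results.

\begin{thm}[Eells-Sampson \cite{ES} and Hartman \cite{Ha} for (i); Donaldson \cite{Don}, Corlette \cite{Co} and Labourie \cite{La} for (ii)]
{\rm (i)} Every continuous map from $M$ into a closed Riemannian manifold of negative curvature is homotopic to a harmonic map. This map is unique unless its image is a point or a closed geodesic.

{\rm (ii)} Every reductive representation $\rho:\pi_1(M)\to{\rm Isom}(\mathbb{H}^n)$ admits a $\rho$-equivariant harmonic map $\tM\to\mathbb{H}^n$.
\end{thm}

The proofs use three properties of the energy: it is bounded below, it is convex along geodesic homotopies, and Bochner's formula bounds its density by its integral. When the metric of the target is indefinite, the energy is unbounded in both directions, every critical point has infinite index and coindex, and the leading term of Bochner's formula has no sign. The aim of this paper is to prove both parts of Theorem 1.1 for indefinite targets of constant curvature. The main results are Theorem 1.5 and Theorem 1.6.

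On the analytic side, Zhu \cite{Zhu} proved that weakly harmonic maps into pseudospheres, pseudohyperbolic spaces and standard stationary Lorentzian manifolds are smooth on surfaces, and in higher dimensions if a Morrey norm of the gradient is small (see also H\'elein \cite{He} and Ai-Zhu \cite{AZ}). Existence theorems were obtained for Lorentzian warped products, where the time function solves a linear equation, by Greco \cite{Gr} and Han-Jost-Liu-Zhao \cite{HJLZ}. On the geometric side, pseudohyperbolic manifolds include the anti-de Sitter spacetimes of Mess \cite{Me} and Barbot-M\'erigot \cite{BM}, and they are a standard setting for Anosov representations since the work of Danciger-Gu\'eritaud-Kassel \cite{DGK1,DGK2}. Here the known existence theorems concern maximal spacelike submanifolds with negative definite normal bundle \cite{ABBZ,BS,CTT,LTW,SST}, or surfaces coming from special Higgs bundles \cite{Nie}. In those results one cannot prescribe both the representation and the metric of the domain. To our knowledge, no counterpart of Theorem 1.1 was known.

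We follow the notation of \cite{Zhu}. For $0\leq\nu\leq n$, let $\Rn$ be $\R^{n+1}$ with a nondegenerate symmetric form $\la\cdot,\cdot\ra$ having $\nu+1$ negative directions, let $\On$ be its orthogonal group, and let
$$\Hn:=\{\,y\in\Rn\mid\la y,y\ra=-1\,\}.$$
Thus $\mathbb{H}^n_0$ consists of two copies of $\mathbb{H}^n$, and $\mathbb{H}^n_1$ is anti-de Sitter space. Changing the sign of the form turns all our statements into statements about pseudospheres. The energy of a map $u$ into $\Hn$ is $E(u)=\frac12\int\la\nabla u,\nabla u\ra$, and a smooth map is harmonic if and only if
\begin{equation}\label{hm}
\Delta u=\lambda u
\end{equation}
for some function $\lambda$. In that case $\lambda=\la\nabla u,\nabla u\ra$. Equivalently,
\begin{equation}\label{cl}
\dv\,(u^i\nabla u^j-u^j\nabla u^i)=0,\qquad i,j=1,\dots,n+1.
\end{equation}
Weakly harmonic maps of class $W^{1,2}$ satisfy \eqref{cl} in the sense of distributions (\cite{Zhu}, Proposition 1.1).

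The role of negative curvature will be played by the first condition below. The name is taken from \cite{DGK1}, where it is used for sets at infinity.

\begin{defi}
A set $S\subset\Rn$ is called nonpositive if $\la y,z\ra\leq0$ for all $y,z\in S$. A set $S\subset\Hn$ is called convex if $\{ty\mid t>0,\ y\in S\}$ is convex.
\end{defi}

Each sheet of $\mathbb{H}^n_0$ is nonpositive. So is any subset of $\Hn$ whose points are pairwise joined by spacelike geodesics, and so is the convex cone generated by a nonpositive set. A nonpositive set may be open and unbounded, so this condition does not give the energy a sign.

We begin with the local theory. Let $B\subset\R^m$ $(m\geq2)$ be the unit ball, with a smooth Riemannian metric $g$ on $\overline B$.

\begin{thm}
Let $u\in W^{1,2}(B,\Hn)$ satisfy \eqref{cl} in $\mathcal{D}'(B)$ and take its values a.e.\ in a nonpositive set. Then $u$ is smooth in $B$.
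\end{thm}

For existence we need a bound in terms of the energy itself, in spite of the cancellations in its integrand.

\begin{thm}
Fix $\eta\in C_0^\infty(B)$ with $\eta\equiv1$ on $B_{1/2}$. Let $u:B\to\Hn$ be a smooth harmonic map with nonpositive image such that
\begin{equation}\label{A}
\int_B\eta^2\,\la\nabla u,\nabla u\ra\leq A.
\end{equation}
Then the function $K(x,y):=-\la u(x),u(y)\ra$ satisfies, for every $k$,
\begin{equation}\label{Kest}
\|K\|_{C^k(B_{1/4}\times B_{1/4})}\leq C,
\end{equation}
where $C$ depends only on $m,n,k,\eta,A$ and on bounds for $g$, $g^{-1}$ and finitely many of their derivatives.
\end{thm}

The induced metric $u^*\la\cdot,\cdot\ra$ is the restriction of $-\nabla_x\nabla_yK$ to the diagonal, so \eqref{Kest} bounds it with all its derivatives.

Next, we use Theorem 1.3 to solve a system on flat bundles. By a \emph{proper cone} in a finite dimensional real vector space $W\neq0$ we mean a closed convex cone $\cC$ which has nonempty interior and contains no line. Its dual is $\cC^*=\{\ell\in W^*\mid\ell\geq0\text{ on }\cC\}$. A \emph{face} of $\cC$ is a convex subcone which contains $y,z\in\cC$ whenever it contains $y+z$.

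\begin{thm}
Let $\rho:\pi_1(M)\to{\rm GL}(W)$ preserve a proper cone $\cC$, but no face of $\cC$ other than $\{0\}$ and $\cC$. Then there are $\lambda\in C^\infty(M)$ and smooth equivariant maps $v:\tM\to\inte\cC$ and $v^*:\tM\to\cC^*$ such that
\begin{equation}\label{sys}
\Delta v=\lambda v,\qquad\Delta v^*=\lambda v^*,\qquad v^*(v)\equiv1.
\end{equation}
The solution is unique up to $(v,v^*)\mapsto(cv,c^{-1}v^*)$, $c>0$. Moreover,
\begin{equation}\label{var}
\int_M\lambda=\min_{\mu\in C^\infty(M)}\left\{{\rm Vol}(M)\,\Lambda(\mu)+\int_M\mu\right\},
\end{equation}
where $\Lambda(\mu)$ is the largest real eigenvalue of $\Delta-\mu$ on equivariant maps $\tM\to W$.
\end{thm}

The pair $(v,v^*)$ is a harmonic map into a pseudohyperbolic space in $W\oplus W^*$. For $\dim W=1$, Theorem 1.4 is the Hodge theorem for $1$-forms. It also applies to every irreducible real representation, through the induced action on the cone of nonnegative quadratic forms.

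As the first application we extend Theorem 1.1 (ii). We call a representation reductive if it is completely reducible. A half-space is a set $\{\ell\geq0\}$, where $\ell\neq0$ is a linear form.

\begin{thm}
Let $\rho:\pi_1(M)\to\On$ be a representation.

{\rm (i)} If $\rho$ is reductive, then there is a $\rho$-equivariant harmonic map $u:\tM\to\Hn$ with nonpositive image if and only if $\rho$ has a nonpositive orbit in $\Hn$.

{\rm (ii)} If $\rho$ is irreducible, then there is a $\rho$-equivariant harmonic map $u:\tM\to\Hn$ with image in a half-space if and only if $\rho$ preserves a nonempty convex subset of $\Hn$. In this case $u$ and $-u$ are the only such maps, and each has nonpositive image.
\end{thm}

Reductivity alone is not sufficient, even for $\mathbb{H}^3_1$ (see Section 6).

To extend Theorem 1.1 (i), we use the class of groups introduced by Danciger-Gu\'eritaud-Kassel \cite{DGK1,DGK2}, in one of its equivalent descriptions. The properties that we need are listed in Section 5.

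\begin{defi}
A torsion-free, non-cyclic discrete group $\Gamma\subset\On$ is called convex cocompact if it is projective Anosov and its limit set lifts to a $\Gamma$-invariant nonpositive cone $\cL$ of nonzero null vectors. We then set
$$\Omega:=\{\,y\in\Hn\mid\la y,z\ra<0\ \text{ for all }z\in\cL\,\},\qquad\cK:={\rm conv}(\cL)\cap\Hn,$$
and call $N=\Omega/\Gamma$ a convex cocompact pseudohyperbolic manifold, with convex core $\cK/\Gamma$.
\end{defi}

For $\nu=0$ these are the non-elementary convex cocompact hyperbolic manifolds, including the closed ones. For $\nu=1$ they include the quasi-Fuchsian globally hyperbolic anti-de Sitter spacetimes of every dimension \cite{Me,BM}.

\begin{thm}
Let $N$ be a convex cocompact pseudohyperbolic manifold. Then every continuous map $f:M\to N$ is homotopic to a smooth harmonic map with image in the convex core. Unless $f_*\pi_1(M)$ is trivial or infinite cyclic, this is the only harmonic map $M\to N$ homotopic to $f$.
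\end{thm}

Finally, by varying the conformal structure we obtain a version of the theorem of Schoen-Yau \cite{SY} and Sacks-Uhlenbeck \cite{SU}.

\begin{thm}
Let $N$ be as in Theorem 1.6, let $\Sigma$ be a closed oriented surface of genus at least two, and let $f:\Sigma\to N$ be continuous and injective on $\pi_1$. Then, for some conformal structure on $\Sigma$, the map $f$ is homotopic to a weakly conformal harmonic map of positive energy. If $N$ is Lorentzian, this map is a spacelike immersion with zero mean curvature outside a proper real analytic subset of $\Sigma$.
\end{thm}

We do not claim that this surface is spacelike when $\nu\geq2$.

Our method is to regard the scalar function $\lambda$ in \eqref{hm} as the unknown. Formula \eqref{var} then replaces the strongly indefinite problem by the minimization of a convex functional. Several ingredients have known sources. Harmonic maps into round spheres arise from eigenvalue optimization in the work of Nadirashvili \cite{Na} and Karpukhin-Stern \cite{KS}. The convexity of principal eigenvalues goes back to Kingman \cite{Ki} and Donsker-Varadhan \cite{DV}. Central projection is a classical device for maps into a hemisphere. The identity \eqref{boch}, which replaces Bochner's formula, is modelled on the second order estimate for mean field games (see \cite{LL,GPV}). The chain argument in the proof of Theorem 1.3 is due to Domar \cite{Dom}.

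Section 2 contains the proofs of Theorem 1.2 and Theorem 1.3. Theorem 1.4 is proved in Section 3, and Theorem 1.5 in Section 4. Section 5 treats convex cocompact targets (Theorem 1.6 and Theorem 1.7). Section 6 gives examples in which nonpositivity fails.

\vskip0.2cm
\noindent{\bf Notation:} We write $b(y,z):=-\la y,z\ra$. The Euclidean ball of radius $r$ about $0$ is $B_r$, and the geodesic ball about $x$ is $B(x,r)$. The operators $\nabla$, $\dv$, $\Delta=\dv\nabla$ and all integrals refer to the metric of the domain. The mean of $f$ over $U$ is $(f)_U$. Functions on $M$ are identified with their lifts to $\tM$. For linear elliptic theory we refer to \cite{GT}.

\vskip0.8cm
\section{Proofs of Theorem 1.2 and Theorem 1.3}
\vskip0.3cm

In Minkowski space, $\sqrt{b(y,y)}$ is concave on the future cone. This is false on nonpositive cones in other signatures, but it remains true up to a dimensional factor.

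\begin{lem}
Let $b$ be a symmetric bilinear form on a finite dimensional vector space, and let $D$ be a compact convex set of dimension at most $n$ with $b\geq0$ on $D\times D$. Then there is an upper semicontinuous concave function $\Phi$ on $D$ such that
\begin{equation}\label{Phi}
\sqrt{b(y,y)}\leq\Phi(y)\leq\sqrt{(n+2)\,b(y,y)},\qquad y\in D.
\end{equation}
\end{lem}

\pr The graph of $\sqrt{b(y,y)}$ over $D$ has a compact convex hull. Let $\Phi(y)$ be the largest $t$ such that $(y,t)$ lies in this hull. Then $\Phi$ is concave and upper semicontinuous, and the first inequality holds. By Carath\'eodory's theorem, $y=\sum t_ay_a$ and $\Phi(y)=\sum t_a\sqrt{b(y_a,y_a)}$ for a convex combination of $n+2$ points $y_a\in D$. Hence
$$b(y,y)\geq\sum t_a^2\,b(y_a,y_a)\geq\frac{\Phi(y)^2}{n+2}.$$
\eop

\noindent{\bf Proof of Theorem 1.2:} Let $S$ be a nonpositive set containing almost all values of $u$. Let $W$ be the quotient of ${\rm span}\,S$ by the kernel of $b|_{{\rm span}\,S}$, let $\bar u$ be the projection of $u$ to $W$, and let $\cC\subset W$ be the closed convex cone generated by the projection of $S$. Then $b$ is nondegenerate on $W$, $b\geq0$ on $\cC\times\cC$, and $\cC$ has an interior point $y_0$. If $z\in\cC$ and $b(z,y_0)=0$, then the linear form $b(z,\cdot)$ has a local minimum at $y_0$, so $z=0$. Therefore $D:=\cC\cap\{b(\cdot,y_0)=1\}$ is compact. Set
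$$w:=b(\bar u,y_0),\qquad V:=\bar u/w\in D.$$
Since $b(V,V)=w^{-2}$, the function $w\in W^{1,2}(B)$ has a positive lower bound. Also $w\nabla V=\nabla\bar u-V\nabla w\in L^2(B)$. As $w$ is a linear function of $u$, the laws \eqref{cl} give
\begin{equation}\label{V}
\dv\,(w^2\nabla(u/w))=0,\qquad\dv\,(w^2\nabla V)=0\qquad\text{in }\mathcal{D}'(B).
\end{equation}

Call a function $f\in W^{1,2}\cap L^\infty(B)$ admissible if it has compact support and $w\nabla f\in L^2$. We claim that the equation for $V$ may be tested with any admissible $f$. Let $f_\epsilon=f*\varrho_\epsilon$ be its mollification. As in the commutator lemma of \cite{DL}, we write in coordinates
$$w\,\partial_if_\epsilon(x)-\partial_i(wf)_\epsilon(x)=\int\big(w(x)-w(x-z)\big)f(x-z)\,\partial_i\varrho_\epsilon(z)\,dz.$$
The right hand side has $L^2$ norm at most $C\|f\|_{L^\infty}\|\nabla w\|_{L^2}$, and $wf\in W^{1,2}$. Thus $w\nabla f_\epsilon$ is bounded in $L^2$. It converges to $w\nabla f$ in $L^1$, hence weakly in $L^2$. This proves the claim.

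Let $\Phi$ be given by Lemma 2.1. It is the infimum of countably many affine functions. By mollifying finite minima of these and adding small constants, we find smooth concave functions $\Phi_k$ on $W$ with $\Phi+1/k\leq\Phi_k\leq C$ and $\Phi_k\to\Phi$ pointwise on $D$. Put $s_k:=\Phi_k(V)$ and $s:=\Phi(V)$. For admissible $\chi\geq0$, we test the equation for $V$ with $\chi\,d\Phi_k(V)$ and get
\begin{equation}\label{sk}
\int w^2\,\nabla s_k\cdot\nabla\chi=-\int\chi\,w^2\,d^2\Phi_k(V)(\nabla V,\nabla V)\geq0.
\end{equation}
The choice $\chi=\zeta^2/s_k$ with $\zeta\in C_0^\infty(B)$ gives
$$\int\zeta^2w^2\,|\nabla\log s_k|^2\leq4\int w^2|\nabla\zeta|^2.$$
Since $1/w\leq s_k\leq C$, it follows that $w\nabla s_k$ is bounded in $L^2_{\rm loc}$ and that $s_k$ and $1/s_k$ are bounded in $W^{1,2}_{\rm loc}$. Hence $s$ and $1/s$ belong to $W^{1,2}_{\rm loc}$, and \eqref{sk} passes to the limit for smooth $\chi$. Let $h:=ws$. Then $w^2\nabla s=-h^2\nabla(1/s)$, so by \eqref{Phi}
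\begin{equation}\label{h}
1\leq h\leq\sqrt{n+2},\qquad\dv\,\big(h^2\nabla(w/h)\big)=-\dv\,(w^2\nabla s)\geq0.
\end{equation}

Thus $w/h$ is a nonnegative $W^{1,2}_{\rm loc}$ subsolution of a uniformly elliptic equation. It is locally bounded (\cite{GT}, Theorem 8.17), and so is $w$. Now \eqref{V} is locally uniformly elliptic, and $V$ is H\"older continuous by the De Giorgi-Nash theorem. Since $w^{-2}=b(V,V)$, Schauder theory shows inductively that $V$ and $w$ are smooth. By the first equation in \eqref{V}, $u$ is smooth. \eop

The function $h$ also gives a mean value inequality for all positive solutions of
\begin{equation}\label{lin}
\Delta\psi=\lambda\psi,\qquad\lambda=\la\nabla u,\nabla u\ra.
\end{equation}

\begin{lem}
Let $u:B\to\Hn$ be a smooth harmonic map with nonpositive image. Then every positive solution $\psi$ of \eqref{lin} on a ball $B(x,r)\subset B_{1/2}$ satisfies
$$\psi(x)^2\leq C\,(\psi^2)_{B(x,r)},$$
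where $C$ depends only on $m$, $n$ and bounds for $g$ and $g^{-1}$.
\end{lem}

\pr Since $w$ is smooth and solves \eqref{lin}, the inequality \eqref{h} says that $\Delta h\leq\lambda h$ in $\mathcal{D}'(B)$. Hence $\dv(h^2\nabla(\psi/h))=\psi\,(\lambda h-\Delta h)\geq0$. We apply Theorem 8.17 of \cite{GT} to $\psi/h$. \eop

\noindent{\bf Proof of Theorem 1.3:} For fixed $y$, the function $K(\cdot,y)\geq0$ solves \eqref{lin} and equals $1$ at $y$. So $K>0$, by the strong maximum principle. Fix a Euclidean ball $B'$ with ${\rm supp}\,\eta\subset B'\Subset B$.

\vskip0.1cm
{\it Step 1. Logarithms of positive solutions.} If $\psi=e^\phi$ solves \eqref{lin}, then
\begin{equation}\label{hj}
\Delta\phi+|\nabla\phi|^2=\lambda.
\end{equation}
For every test function $\chi$ in the domain of $\psi$, integration by parts gives
\begin{equation}\label{form}
\int\lambda\chi^2=\int|\chi\nabla\phi-\nabla\chi|^2-\int|\nabla\chi|^2,
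\end{equation}
and consequently
\begin{equation}\label{cacc}
\int\chi^2|\nabla\phi|^2\leq2\int\lambda\chi^2+4\int|\nabla\chi|^2.
\end{equation}
By \eqref{A} and \eqref{cacc}, every positive solution $e^\phi$ on $B'$ satisfies the first estimate below, and the second then follows from \eqref{form}:
\begin{equation}\label{top}
\int_{B_{1/2}}|\nabla\phi|^2\leq C,\qquad\int\lambda\chi^2\leq C\|\chi\|^2_{C^1}\quad\text{for }\chi\in C_0^\infty(B_{1/2}).
\end{equation}

\vskip0.1cm
{\it Step 2. A Bochner formula with a sign.} Equation \eqref{lin} has a positive solution on $\overline{B'}$. So its Dirichlet problem on $B'$ is uniquely solvable, with a smooth positive Poisson kernel $P$ on $B'\times\partial B'$. In particular
$$K(x,y)=\int_{\partial B'}P(x,p)K(y,p)\,dp.$$
Let $Z$ be the disjoint union of two copies of $\partial B'$, each with half of the surface measure, and let $a\mapsto a^*$ be the involution which exchanges them. Put $\psi_a=P(\cdot,p)$ on the first copy and $\psi_a=K(\cdot,p)$ on the second. Each $\psi_a=e^{\phi_a}$ is a positive solution on $B'$, and the symmetry of $K$ gives
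\begin{equation}\label{dec}
K(x,y)=\int_Z\psi_a(x)\,\psi_{a^*}(y)\,da.
\end{equation}
We drop the index and write $\psi,\psi^*,\phi,\phi^*$. For a family $f=(f_a)$ of functions or tensors, let
$$[f]:=\int_Zf_a\,\psi_a\psi_{a^*}\,da.$$
Since $K(x,x)=1$, this is at each point an average with respect to a probability measure invariant under $*$. By \eqref{dec}, the induced metric is
$$T:=u^*\la\cdot,\cdot\ra=-[\,d\phi\otimes d\phi^*],\qquad{\rm tr}\,T=\lambda.$$
Define
$$e:=\big[|\nabla\phi|^2\big],\qquad q:=e-\lambda=\tfrac12\big[|\nabla\phi+\nabla\phi^*|^2\big]\geq0,\qquad H:=\big[|\nabla^2\phi|^2\big].$$
By \eqref{hj} we have $[\Delta\phi]=-q$. Using also the inequality $-st\geq-\frac14(s+t)^2$, we find
\begin{equation}\label{pt}
|T|\leq e,\qquad T(\xi,\xi)\geq-\tfrac12q\,|\xi|^2,\qquad q^2\leq mH.
\end{equation}
Thus $H$ controls the negative part of $T$.

We apply $\Delta$ to \eqref{hj} and use Bochner's formula for the function $\phi$:
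\begin{equation}\label{b1}
(\Delta+2\nabla\phi\cdot\nabla)\Delta\phi+2|\nabla^2\phi|^2+2\,{\rm Ric}(\nabla\phi,\nabla\phi)=\Delta\lambda.
\end{equation}
As $\psi$ and $\psi^*$ both solve \eqref{lin}, every function $f$ satisfies
$$\psi\psi^*(\Delta f+2\nabla\phi\cdot\nabla f)=\psi^*\Delta(\psi f)-\psi f\Delta\psi^*=\Delta(\psi\psi^*f)-2\dv\,(\psi\psi^*f\,\nabla\phi^*).$$
We take $f=\Delta\phi$, multiply \eqref{b1} by $\psi\psi^*$ and integrate over $Z$. Since $\lambda-[\Delta\phi]=e$, the result is
\begin{equation}\label{boch}
H+\big[{\rm Ric}(\nabla\phi,\nabla\phi)\big]=\tfrac12\Delta e+\dv Y,\qquad Y:=[\Delta\phi\,\nabla\phi^*].
\end{equation}
Note that $|Y|^2\leq mHe$.

\vskip0.1cm
{\it Step 3. Almost monotonicity.} Let $x\in B_{2/5}$ and let $d$ be the distance from $x$. Choose $r_0\in(0,1/3)$, depending only on $g$, so small that $B(x,5r_0)$ is a normal ball contained in $B_{1/2}$. Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For $0<r\leq2r_0$ put $\chi_r:=\zeta(d/r)$ and
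$$I(r):=r^{2-m}\int\chi_r^2\,\lambda,\qquad J(r):=r^{2-m}\int\chi_r^2\,q.$$
We multiply \eqref{boch} by $\chi_r^4$, integrate by parts, and absorb the term containing $Y$ by Young's inequality. This gives $\int\chi_r^4H\leq Cr^{-2}\int\chi_r^2\,e$. By \eqref{pt} and the Cauchy-Schwarz inequality, $J^2\leq C(I+J)$. Hence
\begin{equation}\label{J}
J(r)\leq C\sqrt{1+I(r)^+}.
\end{equation}

On the other hand, \eqref{hm} and $\la u,\nabla u\ra=0$ imply $\dv T=\frac12d\lambda$. So
$$\int\lambda\dv X=2\int T\cdot\nabla X$$
for every compactly supported vector field $X$. Take $X=\chi_r^2\,\nabla(d^2/2)$. Then
$$\nabla X=\chi_r^2\,\big(g+O(r^2)\big)-\beta\,\nabla d\otimes\nabla d,\qquad\beta:=r\,\partial_r(\chi_r^2),\qquad0\leq\beta\leq C\chi_{2r}^2.$$
Using \eqref{pt}, we obtain for $r\leq r_0$
\begin{align*}
rI'(r)&=r^{2-m}\int\big((2-m)\chi_r^2+\beta\big)\lambda\\
&\geq2r^{2-m}\int\beta\,T(\nabla d,\nabla d)-Cr^2\big(I(r)+J(r)\big)\\
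&\geq-CJ(2r)-Cr^2\big(I(r)+J(r)\big).
\end{align*}
The constants here and in \eqref{J} do not change when $r_0$ is decreased. Let $\hat I(r):=1+\sup_{[r,2r_0]}I^+$. Integrating the last inequality and using \eqref{J}, we get
$$\hat I(r)\leq\hat I(r_0)+C\,\hat I(r)^{1/2}\log(r_0/r)+Cr_0^2\,\hat I(r).$$
Fix $r_0$ with $Cr_0^2\leq1/2$. By \eqref{top}, $\hat I(r_0)\leq C$. We conclude that
\begin{equation}\label{I}
I(r)\leq C\log^2r,\qquad0<r\leq r_0.
\end{equation}

\vskip0.1cm
{\it Step 4. An upper bound for positive solutions.} We claim that every positive solution $\psi=e^\phi$ on $B'$ satisfies
\begin{equation}\label{up}
\psi\leq C\exp\big((\phi)_{B_{1/2}}\big)\qquad\text{on }B_{1/3}.
\end{equation}
We may assume that $(\phi)_{B_{1/2}}=0$. Let $x\in B_{2/5}$ and $r\leq r_0$. By \eqref{cacc} with $\chi=\chi_r$, \eqref{I} and Poincar\'e's inequality, the mean oscillation of $\phi$ on $B(x,r)$ is at most $C|\log r|$. By \eqref{top}, $|(\phi)_{B(x,r_0)}|\leq C$. Summation over dyadic radii gives
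\begin{equation}\label{mean}
(|\phi|)_{B(x,r)}\leq C\log^2r.
\end{equation}
Suppose that $t:=\phi(x)$ is large, and take $r=t^{-2}$. By \eqref{mean}, the set $\{\phi>t/2\}$ occupies a fraction at most $Ct^{-1}\log^2t$ of $B(x,r)$. Lemma 2.2 yields
$$e^{2t}\leq Ce^t+C\,\frac{\log^2t}{t}\,\sup_{B(x,r)}e^{2\phi}.$$
So there is $t_0$, depending only on the data, with the following property: if $x\in B_{2/5}$ and $\phi(x)=t\geq t_0$, then $\phi(x')\geq t+1$ for some $x'\in B(x,t^{-2})$. Enlarge $t_0$ so that $\sum_{j\geq0}(t_0+j)^{-2}<{\rm dist}(B_{1/3},\partial B_{2/5})$. If $\phi\geq t_0$ at some point of $B_{1/3}$, iteration produces a sequence in $B_{2/5}$ along which $\phi\to\infty$. This is impossible, because $\phi$ is continuous on $B'$. Hence \eqref{up} holds.

\vskip0.1cm
{\it Step 5. Conclusion.} Let $c_a:=\exp((\phi_a)_{B_{1/2}})$. Jensen's inequality and $[1]=1$ give $\int_Zc_ac_{a^*}\,da\leq1$. The function $w:=\int_Zc_{a^*}\psi_a\,da$ solves \eqref{lin}. By \eqref{up} and \eqref{dec},
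$$C^{-1}=C^{-1}\int_Z\psi_{a^*}\psi_a\,da\leq w\leq C\quad\text{on }B_{1/3},\qquad0<K\leq C\quad\text{on }B_{1/3}\times B_{1/3}.$$
Therefore $G(x,y):=K(x,y)/(w(x)w(y))$ is a bounded solution of the uniformly elliptic equation
$$\dv\,\big(w(x)^2w(y)^2\,\nabla G\big)=0\qquad\text{on }B_{1/3}\times B_{1/3}.$$
The De Giorgi-Nash theorem gives an interior $C^\alpha$ bound for $G$. Since $w(x)^{-2}=G(x,x)$, an interior $C^{k,\alpha}$ bound for $G$ gives one for $w$, and then Schauder's estimate gives an interior $C^{k+1,\alpha}$ bound for $G$. Induction on $k$ proves \eqref{Kest}. \eop

We shall use Theorem 1.3 in the following global form.

\begin{pro}
Let $u:\tM\to\Hn$ be an equivariant harmonic map with nonpositive image, and let $\lambda=\la\nabla u,\nabla u\ra$ satisfy $\int_M\lambda\leq A$. Then $\|\lambda\|_{C^k(M)}\leq C$ for every $k$. The constant depends only on $M,n,k,A$ and the metric of $M$, and it is uniform on $C^\infty$-compact sets of metrics.
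\end{pro}

\pr In any coordinate ball we can choose $\eta$ as in Theorem 1.3 so that $1-\eta^2=\sum_i\chi_i^2$ on $M$, with finitely many smooth functions $\chi_i$, each supported in a coordinate ball. Equation \eqref{lin} has positive solutions on these balls. So \eqref{form} gives $\int\lambda\eta^2\leq A+\sum_i\int|\nabla\chi_i|^2$. Now Theorem 1.3 applies, and $\lambda(x)=\Delta_xK(x,y)|_{y=x}$. \eop

\vskip0.8cm
\section{Flat bundles with an invariant cone}
\vskip0.3cm

This section is devoted to Theorem 1.4, whose hypotheses we assume throughout. Fix $\alpha\in(0,1)$. Equivariant maps from $\tM$ to $W$ or to $W^*$ are sections of flat bundles over $M$, and their norms are taken in this sense.

We use the Krein-Rutman theorem in the following form (\cite{De}, Theorem 19.3). Let $R$ be a compact operator on a real Banach space. Suppose that $R$ maps the nonzero elements of a closed convex cone, which has interior points and contains no line, into the interior of that cone. Then the spectral radius of $R$ is a positive, algebraically simple eigenvalue. It has an eigenvector in the interior of the cone, and a dual eigenvector which is positive on the nonzero elements of the cone.

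\begin{lem}
For $\mu\in C^\alpha(M)$, the operator $\Delta-\mu$ on equivariant maps $\tM\to W$ has a largest real eigenvalue $\Lambda(\mu)$, and the following hold.

{\rm (i)} The eigenspace is spanned by a map $v$ with values in $\inte\cC$. The corresponding eigenspace of maps into $W^*$ is spanned by a map $v^*$ with values in $\cC^*\setminus\{0\}$.

{\rm (ii)} No other eigenvalue has an eigenvector with values in $\cC$.

{\rm (iii)} Normalize $\sigma(\mu):=v^*(v)>0$ by $(\sigma(\mu))_M=1$. Then $\Lambda(\mu)$ and $\sigma(\mu)\in C^{2,\alpha}(M)$ depend smoothly on $\mu$, and locally $v,v^*\in C^{2,\alpha}$ can be chosen to do so. Moreover,
\begin{equation}\label{dL}
d\Lambda(\mu)\,\theta=-\big(\theta\,\sigma(\mu)\big)_M.
\end{equation}
\end{lem}

\pr A partition of unity gives a smooth equivariant map $\xi_0:\tM\to\inte\cC$. For every sufficiently large constant $\kappa$, the operator $L:=\kappa+\mu-\Delta$ sends $\xi_0$ to a map with values in $\inte\cC$.

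We claim that if $L\xi$ has values in $\cC$, then so does $\xi$. Otherwise there is a least $t>0$ such that $\xi+t\xi_0$ has values in $\cC$. For some $\ell\in\cC^*\setminus\{0\}$, the function $f=\ell(\xi+t\xi_0)\geq0$ then vanishes at a point. At this point $Lf\leq0$, whereas $Lf\geq t\,\ell(L\xi_0)>0$. This proves the claim. In particular $L:C^{2,\alpha}\to C^\alpha$ is injective. It has index zero, so it has an inverse $R$, which is compact on $C^\alpha$.

Let $\xi=R\xi'$, where $\xi'\not\equiv0$ has values in $\cC$. For $\ell\in\cC^*$, the strong maximum principle shows that $\ell(\xi)$ is either positive on $\tM$ or identically zero. The forms $\ell$ of the second kind make up an invariant set, and their common zeros in $\cC$ make up an invariant face. This face contains $\xi(\tM)$, so it is $\cC$. Hence only $\ell=0$ is of the second kind, that is, $\xi$ has values in $\inte\cC$.

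The Krein-Rutman theorem now applies to $R$ and the cone of $\cC$-valued maps. We obtain an algebraically simple eigenvalue $\Lambda$ of $\Delta-\mu$, with an eigenvector $v:\tM\to\inte\cC$, such that $(\kappa-\Lambda)^{-1}$ is the spectral radius of $R$. By the Fredholm alternative, the dual eigenvector is integration against an equivariant map $v^*\in C^{2,\alpha}$ which spans the solutions of $\Delta v^*=(\mu+\Lambda)v^*$. Its positivity means that $v^*$ has values in $\cC^*$. For fixed $y\in\inte\cC$, the strong maximum principle applied to $v^*(y)$ shows that $v^*$ vanishes nowhere. Pairing with $v^*$ proves (ii). In particular $\Lambda$ does not depend on $\kappa$. Since $\kappa$ may exceed any given real eigenvalue, $\Lambda$ is the largest one.

An algebraically simple eigenvalue and its eigenvectors continue smoothly under perturbation of $\mu$. The continuation of $v$ stays in $\inte\cC$, so by (ii) the continued eigenvalue is $\Lambda(\mu)$. To obtain \eqref{dL}, we differentiate $\Delta v=(\mu+\Lambda)v$ and integrate against $v^*$. \eop

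For a constant $c$ we have $\Lambda(\mu+c)=\Lambda(\mu)-c$ and $\sigma(\mu+c)=\sigma(\mu)$. In all other directions $\Lambda$ is strictly convex.

\begin{lem}
If $\mu,\theta\in C^\alpha(M)$ and $\theta$ is not constant, then $d^2\Lambda(\mu)(\theta,\theta)>0$.
\end{lem}

\pr Let $v_t$ be the eigenvector for $\mu+t\theta$. For $\ell\in\cC^*\setminus\{0\}$ put $\phi_t(x,\ell):=\log\ell(v_t(x))$. Then
$$\Delta\phi_t+|\nabla\phi_t|^2=\mu+t\theta+\Lambda(\mu+t\theta).$$Denote derivatives at $t=0$ by dots, and let $L_\ell:=\Delta+2\nabla\phi_0(\cdot,\ell)\cdot\nabla$. We get
$$L_\ell\,\dot\phi=\theta+\dot\Lambda,\qquad L_\ell\,\ddot\phi+2|\nabla\dot\phi|^2=\ddot\Lambda.$$
The continuous function $\ddot\phi(x,\ell)$ is invariant under scaling of $\ell$ and under the diagonal action of $\pi_1(M)$. So it attains its minimum at some pair $(x_0,\ell_0)$. Suppose that $\ddot\Lambda\leq0$. Then $L_{\ell_0}\ddot\phi(\cdot,\ell_0)\leq0$, and the strong maximum principle shows that $\ddot\phi(\cdot,\ell_0)$ is constant on $\tM$. The second equation now gives $\nabla\dot\phi(\cdot,\ell_0)\equiv0$, and the first gives $\theta\equiv-\dot\Lambda$. This is a contradiction. \eop

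\begin{lem}
The map $\sigma:C^\alpha(M)\to\{f\in C^{2,\alpha}(M)\mid(f)_M=1\}$ has open image.
\end{lem}

\pr We differentiate the identity $\Delta\sigma=2(\mu+\Lambda)\sigma+2\nabla v^*\cdot\nabla v$ in the direction $\theta$:
$$\Delta\dot\sigma=2\sigma\theta+2\dot\Lambda\sigma+2(\mu+\Lambda)\dot\sigma+2\nabla\dot v^*\cdot\nabla v+2\nabla v^*\cdot\nabla\dot v.$$
Here $\dot v,\dot v^*,\dot\sigma$ are bounded in $C^{2,\alpha}$ by $C\|\theta\|_{C^\alpha}$. So $(\Delta-1)\circ d\sigma(\mu)$ is the sum of multiplication by $2\sigma$ and a compact operator on $C^\alpha$. Therefore $d\sigma(\mu):C^\alpha\to C^{2,\alpha}$ is Fredholm of index zero. By \eqref{dL}, $d^2\Lambda(\mu)(\theta,\theta)=-(\theta\dot\sigma)_M$, so Lemma 3.2 shows that the kernel consists of the constants. Hence the range is the whole space of functions with mean zero, and the implicit function theorem applies. \eop

\noindent{\bf Proof of Theorem 1.4:} By Lemma 3.1, solutions of \eqref{sys}, up to the stated scaling, correspond to potentials $\lambda$ with
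\begin{equation}\label{crit}
\Lambda(\lambda)=0,\qquad\sigma(\lambda)\equiv1.
\end{equation}
By \eqref{dL}, the second condition says that $\lambda$ is a critical point of $\mu\mapsto\Lambda(\mu)+(\mu)_M$. This functional is strictly convex modulo constants, by Lemma 3.2. Uniqueness and \eqref{var} follow, and it remains to find a smooth solution of \eqref{crit}.

Assume first that $m=\dim M\geq3$, and let $g$ be the metric of $M$. The functions $\sigma_t:=(1-t)\sigma(0)+t$, $t\in[0,1]$, are smooth and positive, with mean $1$. Let $\mathcal{T}$ be the set of $t$ for which $\sigma_t$ lies in the image of $\sigma$. It contains $0$, and it is open in $[0,1]$ by Lemma 3.3.

To see that $\mathcal{T}$ is closed, let $\sigma(\mu)=\sigma_t$, with $\mu$ normalized by $\Lambda(\mu)=0$. We give $W\oplus W^*$ the invariant form
\begin{equation}\label{split}
\la(y,\ell),(y',\ell')\ra:=-\tfrac12\big(\ell(y')+\ell'(y)\big)
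\end{equation}
and set $U:=(v,v^*)$ and $u:=U/\sqrt{\sigma_t}$. Then $\la u,u\ra=-1$, and $u$ has values in the nonpositive cone $\cC\times\cC^*$. Since $\Delta U=\mu U$,
$$\dv\,\big(\sigma_t(u^i\nabla u^j-u^j\nabla u^i)\big)=\dv\,(U^i\nabla U^j-U^j\nabla U^i)=0.$$
This is \eqref{cl} for the metric $g_t:=\sigma_t^{2/(m-2)}g$. So $u$ is harmonic for $g_t$, and in particular smooth. Pairing $\Delta U=\mu U$ with $u$ gives, in the metric $g$,
\begin{equation}\label{mu}
\mu=\la\nabla u,\nabla u\ra+\frac{\Delta\sqrt{\sigma_t}}{\sqrt{\sigma_t}}.
\end{equation}
Convexity and \eqref{dL} imply $\Lambda(0)\geq\Lambda(\mu)-d\Lambda(\mu)\mu=(\mu\sigma_t)_M$. Hence the energy of $u$ for $g_t$ satisfies
$$2E_{g_t}(u)=\int_M\sigma_t\,\la\nabla u,\nabla u\ra\leq{\rm Vol}(M)\,\Lambda(0)+\int_M|\nabla\sqrt{\sigma_t}|^2\leq C,$$
with $C$ independent of $t$. Proposition 2.1 and \eqref{mu} now bound $\mu$ in every $C^k(M)$, uniformly for $t\in\mathcal{T}$. By the Arzel\`a-Ascoli theorem and the continuity of $\sigma$, the set $\mathcal{T}$ is closed. Thus $1\in\mathcal{T}$, which gives a smooth solution of \eqref{crit}.

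If $m\leq2$, we solve \eqref{crit} on the product of $M$ with a flat torus $T^2$, extending $\rho$ trivially to $\pi_1(T^2)$. By uniqueness, the potential is invariant under translations of $T^2$, so it is a function $\lambda$ on $M$. By Lemma 3.1, its principal eigenvectors on $M\times T^2$ are the pull-backs of those on $M$. Hence $\lambda$ solves \eqref{crit} on $M$. \eop

\vskip0.8cm
\section{Equivariant harmonic maps into $\Hn$ $(0\leq\nu\leq n)$}
\vskip0.3cm

For orthogonal representations the two components of \eqref{sys} can often be identified.

\begin{lem}
Let $\rho:\pi_1(M)\to\On$, let $W\subset\Rn$ be an invariant subspace, and let $\cC\subset W$ satisfy the hypotheses of Theorem 1.4. Assume that
\begin{equation}\label{time}
b(y,y)>0\qquad\text{for all }y\in\inte\cC.
\end{equation}
Then there is exactly one equivariant harmonic map $u:\tM\to\Hn$ with values in $\cC$. Its image is nonpositive, and $2E(u)$ equals the minimum in \eqref{var}.

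Condition \eqref{time} holds if $\cC$ is nonpositive and $b|_W\neq0$.
\end{lem}

\pr Let $(\lambda,v,v^*)$ be given by Theorem 1.4. The equivariant map $b(v,\cdot)|_W$ solves the same linear equation as $v^*$. By Lemma 3.1 it equals $cv^*$ for a constant $c$, and $c=b(v,v)>0$. So $u:=v/\sqrt c$ has values in $\Hn$ and satisfies \eqref{hm}. Moreover, $b(u(x),u(y))=v^*(x)(v(y))\geq0$ and $2E(u)=\int_M\lambda$.

Let $u'$ be another such map, with $\Delta u'=\lambda'u'$. By Lemma 3.1, $\Lambda(\lambda')=0$, and $u'$ and $b(u',\cdot)|_W$ span the two eigenspaces. Hence $\lambda'$ satisfies \eqref{crit}. It follows that $\lambda'=\lambda$ and $u'=u$.

For the last assertion, choose $z_1,z_2\in\cC$ with $b(z_1,z_2)>0$. If $y\in\inte\cC$, then $y-\epsilon(z_1+z_2)\in\cC$ for some $\epsilon>0$, so $b(y,y)\geq2\epsilon^2b(z_1,z_2)$. \eop

\noindent{\bf Proof of Theorem 1.5:} (i) The image of an equivariant map contains an orbit, so the condition is necessary. Conversely, let $y\in\Hn$ have a nonpositive orbit, with span $W_0$. The kernel of $b|_{W_0}$ has an invariant complement $W_1$ in $W_0$. Projection to $W_1$ preserves $b$, so we may assume that $W_0=W_1$ is nondegenerate. The closed convex cone $\cC_0$ generated by the orbit is nonpositive. It contains no line, because $\pm z\in\cC_0$ implies $z\perp W_0$.

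Let $W$ be an invariant subspace of least dimension such that $\cC:=\cC_0\cap W\neq\{0\}$. Then $\cC$ spans $W$. Any smaller face spans a smaller subspace, so $\cC$ satisfies the hypotheses of Theorem 1.4. If $b|_W\neq0$, Lemma 4.1 gives the required map.

Suppose that $b|_W=0$. Let $W''$ be an invariant complement of $W^\perp$ in $\Rn$, so that $b$ puts $W$ and $W''$ in duality. Define the equivariant map $\iota:W''\to W$ by $b(\iota z,z')=b(z,z')$ for all $z'\in W''$. Then
$$W':=\{z-\tfrac12\iota z\mid z\in W''\}$$
is invariant, isotropic and dual to $W$. Hence $W\oplus W'\subset\Rn$ is equivariantly isometric to $W\oplus W^*$ with the form \eqref{split}. Under this isometry, the pair $(v,v^*)$ of Theorem 1.4 is a harmonic map into $\Hn$ with nonpositive image.

(ii) Let $\cC\neq\{0\}$ be an invariant closed convex cone contained in a half-space. By irreducibility, $\cC\cap(-\cC)=\{0\}$, and every nonzero invariant face spans $\Rn$. So $\cC$ satisfies the hypotheses of Theorem 1.4 with $W=\Rn$.

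Suppose that $\rho$ preserves a nonempty convex set $S\subset\Hn$. The cone $\{ty\mid t>0,\ y\in S\}$ is convex and does not contain $0$, so its closure $\cC$ lies in a half-space. This cone contains $\inte\cC$, so \eqref{time} holds. Lemma 4.1 gives a harmonic map $u$ into $\cC$ with nonpositive image.

Now let $u'$ be any equivariant harmonic map into a half-space, with $\Delta u'=\lambda'u'$. We apply Lemma 3.1 to the closed convex cone $\cC'$ generated by its image. It shows that $\Lambda(\lambda')=0$ and, since $b(u',u')=1$, that $b(u',\cdot)$ has values in $(\cC')^*$. So the image of $u'$ is nonpositive. The positive linear combinations of its points, normalized to lie in $\Hn$, form an invariant convex set. This proves the equivalence.

Finally, the largest real eigenvalue $\Lambda(\lambda')=0$ is defined without reference to a cone. By Lemma 3.1 for $\cC$, one of the maps $\pm u'$ has values in $\cC$. By Lemma 4.1, $u'=\pm u$. \eop

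\vskip0.8cm
\section{Harmonic maps into convex cocompact manifolds}
\vskip0.3cm

Let $\Gamma$, $\cL$, $\Omega$ and $\cK$ be as in Definition 1.2. We use the following known facts. The first three are standard properties of projective Anosov groups (see \cite{GW,GGKW}), and the last is proved in \cite{DGK1,DGK2}.

\begin{itemize}
\item[(a)] The group $\Gamma$ is word hyperbolic, and the space of rays of $\cL$ is equivariantly homeomorphic to the Gromov boundary $\partial\Gamma$. If $z,z'\in\cL$ lie on distinct rays, then $b(z,z')>0$.
\item[(b)] Every sequence of distinct elements of $\Gamma$ has a subsequence such that $\gamma_k/\|\gamma_k\|\to b(\cdot,z_-)\,z_+$, where $z_\pm\in\cL$ lie over $\lim\gamma_k^{\pm1}\in\partial\Gamma$.
\item[(c)] There is $\tau_0>0$ such that every $\gamma\neq1$ has eigenvectors in $\cL$ with eigenvalues $e^{\pm\tau}$, for some $\tau\geq\tau_0$.
\item[(d)] The quotient $\cK/\Gamma$ is compact.
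\end{itemize}

By (a), $\Omega$ is open and contains the nonpositive set $\cK$. By (b), $\Gamma$ acts properly discontinuously on $\Omega$, and hence freely. If $y\in\Omega$ and $y'\in\cK$, then $b(y,y')>0$. So the segment $[y,y']$ projects radially to a geodesic segment in $\Omega$. Consequently, an equivariant map into $\cK$ is equivariantly homotopic to every continuous map into $\Omega$ which is equivariant for the same homomorphism.

\vskip0.2cm
\noindent{\bf Proof of Theorem 1.6:} Lift $f$ to a map $\tM\to\Omega$ which is equivariant for $\rho:\pi_1(M)\to\Gamma$, and let $G:=\rho(\pi_1(M))$. We have to find a $\rho$-equivariant harmonic map into $\cK$.

Suppose that $G$ is trivial or cyclic. By (a) and (c), there are $z_\pm\in\cL$ with $b(z_+,z_-)=1/2$ and a homomorphism $\tau:\pi_1(M)\to\R$ such that $\rho(\gamma)z_\pm=e^{\pm\tau(\gamma)}z_\pm$. The Hodge theorem gives a harmonic function $\phi$ on $\tM$ with periods $\tau$, and we take $u=e^\phi z_++e^{-\phi}z_-$.

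Otherwise $G$ is a non-elementary subgroup of a hyperbolic group, so it acts minimally on its limit set in $\partial\Gamma$. Let $\cL_G\subset\cL$ be the cone over this limit set, let $W:={\rm span}\,\cL_G$, and let $\cC:={\rm conv}(\cL_G)\cup\{0\}$. By (a), $\cC$ is a nonpositive proper cone in $W$, and $b|_W\neq0$. A nonzero face of $\cC$ is closed and contains a ray of $\cL_G$. If it is invariant, it equals $\cC$ by minimality. So Lemma 4.1 gives a unique equivariant harmonic map into $\cC\cap\Hn\subset\cK$.

It remains to show that every $\rho$-equivariant harmonic map $u:\tM\to\Omega$ has values in $\cC$. Let $\Delta u=\lambda u$, and let $v:\tM\to\inte\cC$ be the eigenvector of Lemma 3.1 for $\lambda$. By the definition of $\Omega$ we have $b(u,v)>0$. Green's formula gives $\Lambda(\lambda)\int_Mb(u,v)=0$, so $\Lambda(\lambda)=0$. Thus $b(u,\cdot)|_W$ and $b(v,\cdot)|_W$ lie in the same one-dimensional eigenspace. Hence there is $t>0$ such that
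$$\xi:=u-tv\quad\text{satisfies}\quad\Delta\xi=\lambda\xi,\qquad\xi\perp W.$$
Fix $y_0\in\cK$ and $y\in\Rn$. Put $w:=b(v,y_0)>0$ and $F:=b(\xi,y)/w$. These are functions on the noncompact manifold $\tM/\ker\rho$, and $\dv(w^2\nabla F)=0$.

We claim that $F\to0$ at infinity. After passing to a subsequence, a divergent sequence has the form $\gamma_kx_k$, where $x_k\to x$ and the elements $\gamma_k\in G$ are as in (b), with $z_\pm\in\cL_G\subset W$. Then
$$F(\gamma_kx_k)\ \longrightarrow\ \frac{b(\xi(x),z_-)\,b(z_+,y)}{b(v(x),z_-)\,b(z_+,y_0)}=0,$$
where the denominator is positive because $\cK\subset\Omega$. By the maximum principle, $F\equiv0$. As $y$ is arbitrary, $\xi\equiv0$, and $u=tv$ has values in $\cC$. \eop

\noindent{\bf Proof of Theorem 1.7:} We follow the scheme of \cite{SY}, with substitutes for the steps that use the positivity of the metric. For a metric $g$ on $\Sigma$, let $u:\widetilde\Sigma\to\cK$ be a lift of the harmonic map homotopic to $f$, let $\lambda=\la\nabla u,\nabla u\ra$, and let $\mathcal{E}(g):=\int_\Sigma\lambda$. The number $\mathcal{E}(g)$ depends only on the conformal class of $g$. Fix $y_0\in\cK$.

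First, we claim that
\begin{equation}\label{pos}
\int_\Sigma|\nabla\chi|^2+\lambda\chi^2>0\qquad\text{for all }\chi\in C^\infty(\Sigma)\setminus\{0\}.
\end{equation}
Let $\Lambda_0$ be the largest eigenvalue of $\Delta-\lambda$ on functions on $\Sigma$, with eigenfunction $\psi>0$. The function $w=b(u,y_0)$ tends to infinity on $\widetilde\Sigma$, by (b), and $\dv(\psi^2\nabla(w/\psi))=-\Lambda_0\,w\psi$. As $w/\psi$ attains its minimum and is not constant, the strong maximum principle gives $\Lambda_0<0$. This is \eqref{pos}. In particular $\mathcal{E}(g)>0$.

Next, suppose that $(\Sigma,g)$ contains a conformal cylinder $(\R/\mathbb{Z})\times(0,L)$ with essential core curve and $L>2$. Let $z\in\cL$ be an eigenvector, as in (c), for the corresponding element of $\Gamma$. Then $\phi:=\log b(u,z)$ satisfies \eqref{hj}, and $d\phi$ is a closed form on the cylinder with period at least $\tau_0$ in absolute value. Write $1=\chi^2+\chi_0^2$ on $\Sigma$, where $\chi$ is supported in the cylinder and equals $1$ on $(\R/\mathbb{Z})\times[1,L-1]$, and the Dirichlet integrals of $\chi$ and $\chi_0$ are bounded independently of $L$. By \eqref{cacc} for $\chi$ and \eqref{pos} for $\chi_0$,
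\begin{equation}\label{collar}
\mathcal{E}(g)\geq\tfrac12\tau_0^2\,(L-2)-C.
\end{equation}

Let $g_j$ be a minimizing sequence of hyperbolic metrics for $\mathcal{E}$. By \eqref{collar} and the collar lemma, their injectivity radii are bounded below. By Mumford's compactness theorem, after passing to a subsequence there are diffeomorphisms $\varphi_j$ such that the metrics $\varphi_j^*g_j$ converge smoothly. Let $u_j$ be lifts of the harmonic maps homotopic to $f\circ\varphi_j$ for these metrics, equivariant for homomorphisms $\rho_j$. By (d), we may choose the lifts so that the points $u_j(x_0)$ stay in a compact subset of $\cK$, for some fixed $x_0$.

Proposition 2.1 bounds the potentials $\lambda_j$ in every $C^k$. On $\cK$ we have $|y|\leq C\,b(y,y_0)$. So Harnack's inequality for $b(u_j,y_0)$ and Schauder's estimates show that a subsequence of $u_j$ converges in $C^\infty_{\rm loc}(\widetilde\Sigma)$. Since $\Gamma$ acts properly discontinuously on $\cK$ and $\pi_1(\Sigma)$ is finitely generated, $\rho_j$ is constant along a further subsequence. The limit is therefore the harmonic map in the homotopy class of some $f\circ\varphi_j$. Pulling back by $\varphi_j^{-1}$, we see that $\mathcal{E}$ attains its minimum at a metric $g$.

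Let $u$ and $\lambda$ correspond to this metric. Given a smooth trace-free symmetric endomorphism $S$ of $T\Sigma$, put $g^t:=g(e^{-tS}\cdot,\cdot)$. These metrics have the same area form as $g$, and their Laplacians are $\dv(e^{tS}\nabla\,\cdot\,)$. Let $\Lambda_t$ be the eigenvalue of Lemma 3.1 for the metric $g^t$, the fixed potential $\lambda$ and the cone in the proof of Theorem 1.6. It is smooth in $t$ and vanishes at $t=0$. By \eqref{var},
$${\rm Vol}(\Sigma)\,\Lambda_t+\int_\Sigma\lambda\geq\mathcal{E}(g^t)\geq\mathcal{E}(g)=\int_\Sigma\lambda.$$
So its derivative vanishes at $t=0$. Differentiating the eigenvalue equation and pairing with $u$, we obtain
$$0=\int_\Sigma b\big(\dv(S\nabla u),u\big)=\int_\Sigma\la S\nabla u,\nabla u\ra.$$
As $S$ is arbitrary, $u^*\la\cdot,\cdot\ra=\frac12\lambda g$, that is, $u$ is weakly conformal.

A Lorentzian manifold has no negative definite tangent plane, so $\lambda\geq0$ when $\nu=1$. The function $\lambda$ is real analytic for the hyperbolic metric $g$, and it is not identically zero. On $\{\lambda>0\}$ the map $u$ is a conformal harmonic spacelike immersion, so its mean curvature vanishes. \eop

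\vskip0.8cm
\section{Examples without nonpositivity}
\vskip0.3cm

Theorem 1.1 (ii) does not extend word for word to anti-de Sitter space. Identify $\R^4_2$ with $\mathbb{C}^2$, with quadratic form $-{\rm Re}(z_1\bar z_2)$. Let $M=\R/\mathbb{Z}$, and let the generator of $\pi_1(M)$ act by the isometry
$$(z_1,z_2)\mapsto\left(2iz_1,\tfrac i2z_2\right).$$
This representation is reductive, and continuous equivariant maps exist because $\mathbb{H}^3_1$ is connected. An equivariant harmonic map would be a geodesic or a constant, so its image would span an invariant real subspace of dimension one or two. The only such subspaces are $\mathbb{C}\times\{0\}$ and $\{0\}\times\mathbb{C}$, which do not meet $\mathbb{H}^3_1$. Hence there is no equivariant harmonic map.

In Theorem 1.2, the bound $\la u(x),u(y)\ra\leq0$ cannot be replaced by $\la u(x),u(y)\ra\leq\epsilon$ for any $\epsilon>0$ independent of the dimensions. Let $m\geq3$. Give the trace-free symmetric $m\times m$ matrices the form $\la X,Y\ra=-{\rm tr}(XY)$, embed this space isometrically in some $\Rn$, and consider the cone over the Veronese map,
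$$u(x):=\sqrt{\frac m{m-1}}\left(\frac{xx^T}{|x|^2}-\frac1mI_m\right),\qquad x\in B\setminus\{0\}.$$
Then $u\in W^{1,2}\cap L^\infty(B,\Hn)$ and $\Delta u=-2m|x|^{-2}u$ in $\mathcal{D}'(B)$ for the Euclidean metric, so $u$ is weakly harmonic. It satisfies
$$\la u(x),u(y)\ra=\frac1{m-1}\left(1-m\,\frac{(x\cdot y)^2}{|x|^2|y|^2}\right)\leq\frac1{m-1},$$
and it is discontinuous at the origin.

\end{document}
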